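\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{lemmaa}{Lemma A}
\newtheorem*{lemmab}{Lemma B}
\numberwithin{equation}{section}

\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bM}{\mathbf{M}}

\begin{document}

\title{Transitive generalized octagons and Ree groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite thick generalized octagon with a point-transitive automorphism group is a Ree--Tits octagon or its dual. We also prove that a point-transitive group of a finite thick generalized hexagon has no non-trivial soluble normal subgroup. It follows that no finite thick generalized hexagon or octagon has a Singer group.
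\end{abstract}

\maketitle

\section{Introduction}

A theorem of Ostrom and Wagner from 1959 says that a finite projective plane is Desarguesian as soon as its automorphism group is $2$-transitive on points \cite{ow}. Whether transitivity is enough is a well-known open question. The same question can be asked of the other finite thick generalized polygons: the quadrangles, hexagons and octagons. For quadrangles the answer is no. For hexagons and octagons the question was taken up in 1993 by Buekenhout and Van Maldeghem, who settled it for the almost simple groups in the Atlas \cite{bvm93}.

Later work has assumed more than transitivity. The same authors classified the distance-transitive polygons \cite{bvm94}. Schneider and Van Maldeghem showed that a flag-transitive group which is primitive on points and on lines is almost simple of Lie type \cite{svm}, and Bamberg, Glasby, Popiel, Praeger and Schneider reached this conclusion from point-primitivity alone \cite{bgpps}. Primitive actions of the Suzuki and Ree groups, and of linear groups on subspaces, are treated in \cite{mp,gpp}. A recent summary is \cite[Table 1]{arumugam}.

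We prove two theorems in which the only hypothesis is transitivity on points. The first applies to both kinds of polygon.

\begin{theorema}
Let $G$ be a point-transitive group of automorphisms of a finite thick generalized hexagon or octagon. Then $G$ has no non-trivial soluble normal subgroup.
\end{theorema}

The second answers the question completely for octagons.

\begin{theoremb}
Let $G$ be a point-transitive group of automorphisms of a finite thick generalized octagon $\Gamma$. Then, for some $q=2^{2a+1}$, the octagon $\Gamma$ is the Ree--Tits octagon of order $(q,q^2)$ or its dual, and $G$ has socle ${}^2F_4(q)'$.
\end{theoremb}

We do not obtain the corresponding classification of hexagons. We can, however, decide whether they have \emph{Singer groups}, that is, groups acting regularly on points. This was previously ruled out for the classical examples and, for groups that are also regular on lines, for hexagons of order $(s,s)$ with $6\nmid s$ or $5\mid s+1$; see \cite[\S3]{vdj}.

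\begin{corollary}\label{c: singer}
No finite thick generalized hexagon or octagon has a Singer group. In particular neither its point graph nor its incidence graph is a Cayley graph.
\end{corollary}

\subsection{Methods and structure}

Our strategy comes from Gill's paper on transitive projective planes \cite{gill}. There, Baer's theorem gives the exact number of fixed points of an involution. Transitivity then forces a large factor of the number of points to divide the size of its conjugacy class. Gill contradicts this with a purely group-theoretic bound on the $p'$-part of an index, using the semiregularity of the Fitting subgroup. He also passes to the fixed subplane, on which the centralizer is again transitive.

In \S\ref{s: framework} we find a substitute for Baer's count: for an automorphism of prime order without fixed points, a certain trace is known exactly. Gill's counting argument then shows that a semiregular abelian group is too small to be a union of conjugacy classes. This gives Theorem A in \S\ref{s: thma}.

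For Theorem B we show, by passing to fixed suboctagons, that suitable $2$-local subgroups fix a point or a line. The index of the stabilizer then has a large $p'$-part for every odd prime $p$. The opposing bound is the following lemma, proved in \S\ref{s: lemmaa}. We write $k=k_pk_{p'}$, where $k_p$ is a power of $p$ and $p\nmid k_{p'}$, and we put $\gamma(3)=80$ and $\gamma(p)=2$ for $p\geq5$.

\begin{lemmaa}
Let $T$ be a simple group of Lie type in odd characteristic $p$, other than the six groups in \eqref{e: small}. Let $N$ be the subgroup defined in \S\ref{ss: N}, and let $N\leq L<T$. Then
$$|T:L|_{p'}\leq\gamma(p)\,|T:L|_p,$$
unless $T=\PSL_n(3)$ with $n$ odd and $O_3(L)\neq1$.
\end{lemmaa}

In most cases $N$ is the normalizer of a maximal torus. Theorem B and Corollary~\ref{c: singer} are proved in \S\ref{s: thmb}. Theorem B depends on the Classification of Finite Simple Groups. Theorem A does not, and the corollary needs only the Odd Order Theorem.

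\subsection{Attribution}

The trace method goes back to Benson \cite{benson}, and was applied to hexagons and octagons in \cite{ttvm}. Modular vanishing of characters has been used for regular groups on quadrangles and strongly regular graphs by Ott and by Nelson and Swartz; see \cite{ns}. Building a quadrangle from commuting automorphisms is a device of \cite{svm,bgpps}. The odd degree theorem was first applied to planes by Kantor \cite{kantor}, and the $p$-part of the number of points is exploited in \cite{mp}. The weak closure of $O_2(A)$ in Lemma~\ref{l: local} is essentially known \cite{bmo}; we include a proof.

\section{A framework for the two theorems}\label{s: framework}

\subsection{Some background on polygons}

Except in \S\ref{s: lemmaa}, $\Gamma$ is a finite thick generalized $n$-gon of order $(s,t)$, with $n\in\{6,8\}$. We identify $\Gamma$ with its incidence graph and measure distances there. A \emph{vertex} is a point or a line, and automorphisms preserve the two types. We write $x\sim y$ for distinct collinear points.

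Put $Q=st$. If $n=6$ then $Q=u^2$ for a positive integer $u$. If $n=8$ then $2Q=u^2$, and also $s\leq t^2$ and $t\leq s^2$ \cite[\S1.7]{vm}. Let $\mathcal W$ be $\{\pm u\}$ or $\{0,\pm u\}$ respectively, and for $w\in\mathcal W$ define
$$\Phi_w=Q+1-w,\qquad \mu_w=s+t+w,\qquad \theta=(s+1)(t+1)=\Phi_w+\mu_w.$$
The $\Phi_w$ are odd, coprime to $Q$ and pairwise coprime. With $\Phi=\prod_w\Phi_w$, there are $v=(s+1)\Phi$ points and $(t+1)\Phi$ lines.

Let $\Fix(Y)$ be the subgraph fixed by $Y\leq\Aut(\Gamma)$. The next lemma is standard \cite[Theorems 4.4.2 and 1.8.8]{vm}; part (3) is due to Thas.

\begin{lemma}\label{l: fix}\mbox{}
\begin{enumerate}
\item $\Fix(Y)$ contains the geodesic between any two of its vertices that are not opposite. It is a possibly empty set of mutually opposite vertices, a tree of diameter at most $n$, or a weak sub-$n$-gon.
\item If $\Fix(Y)$ contains a cycle, and contains all neighbours of two adjacent vertices, then $Y=1$.
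\item A proper thick suboctagon has order $(s',t')$ with $s'<s$ and $t'<t$.
\end{enumerate}
\end{lemma}

A group preserving a tree in $\Gamma$ fixes a central vertex of that tree. Since $\Gamma$ has no triangles or quadrangles, we also have the following.

\begin{lemma}\label{l: quad}
Let $x\neq x'$ and $y\neq y'$ be points with $x\sim y\sim x'\sim y'\sim x$. Then all four lie on one line.
\end{lemma}

A \emph{cover} is a set of lines whose union contains every point.

\begin{lemma}\label{l: cover}
A cover contains two lines at distance at most $4$, and an automorphism fixing every line of a cover is trivial. If $G$ is point-transitive, then each $G$-orbit on lines is a cover of size $k\Phi$ with $k\leq t+1$, and no non-trivial normal subgroup of $G$ fixes a vertex.
\end{lemma}
\begin{proof}
Let $x$ lie on a line $\ell$ of the cover. Choose $y\sim x$ off $\ell$, and a line $\ell'$ of the cover through $y$. Then $x$ lies on the geodesic from $\ell$ to $\ell'$, which has length $2$ or $4$. This gives the first sentence. For the second, let $k$ be the number of lines of the orbit through a point, and count flags.
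\end{proof}

\subsection{Traces and class sizes}

Let $A_i$ be the $0,1$-matrix, indexed by points, of the relation of being at distance $2i$. For $g\in\Aut(\Gamma)$ let $\alpha_i(g)=\tr(gA_i)$ be the number of points moved a distance $2i$. The matrix $M=(t+1)I+A_1$ has the simple eigenvalue $\theta$, and its other eigenvalues are $0$ and the $\mu_w$ \cite[\S6.5]{bcn}. The corresponding eigenspaces afford integer-valued characters $1$, $\kappa$ and $\chi_w$.

Put $F(X)=\prod_w(X-\mu_w)$. The three-term recurrence for the $A_i$ gives
\begin{align}
M(M-\mu_wI)&=A_2+(t+1-w)A_1+(t+1)(1-w)I,\label{e: quadratic}\\
F(M)&=\sum_{i=0}^{n/2-1}\frac{1-(-s)^{n/2-i}}{1+s}A_i.\label{e: F}
\end{align}
We have $F(\theta)=\Phi$. If $n=6$ then $\Phi-F(0)=(s^2-1)(t^2-1)$. If $n=8$ then $F(0)=-\Pi$, where $\Pi=(s+t)(s^2+t^2)$; here $s\Pi<\Phi$, because $s^4\leq Q^3/2$ and $s^3t,\,st^3\leq Q^3/4$. In both cases
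\begin{equation}\label{e: F0}
0<\Phi-F(0)<v/s.
\end{equation}

\begin{lemma}\label{l: brauer}
Let $g$ have prime order $p$, and let $M_g$ be the reduction modulo $p$ of the submatrix of $M$ indexed by the fixed points of $g$. For $\lambda\in\mathbb F_p$, the trace of $g$ on the sum of the eigenspaces of $M$ with eigenvalue congruent to $\lambda$ equals the algebraic multiplicity of $\lambda$ as an eigenvalue of $M_g$.
\end{lemma}
\begin{proof}
The projection onto this sum is a polynomial $e(M)$ with $p$-integral coefficients. Its image is a direct summand of the permutation $\mathbb Z_p\langle g\rangle$-module, so it is a sum of trivial and regular modules. The trace of $g$ is the number of trivial summands, which is the dimension of the Brauer quotient \cite{broue}. That quotient is the image of $e(M_g)$, the generalized $\lambda$-eigenspace of $M_g$.
\end{proof}

Suppose that a prime $p$ divides $\Phi_w$. Then $p\nmid 2u$, so the numbers $\mu_{w''}$, for $w''\in\mathcal W$, are distinct modulo $p$. Define $w'\in\mathcal W$ by the condition $p\mid\mu_{w'}$ if this can be met, and put $w'=w$ otherwise.

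\begin{lemma}\label{l: trace}
Let $g$ have prime order $p$ and fix no point.
\begin{enumerate}
\item If $p\nmid\Phi$, then $\tr(gF(M))=\Phi-F(0)$.
\item If $p\mid\Phi_w$, then $\alpha_1(g)\equiv\Phi_w\pmod{\mu_{w'}}$ and
$$\alpha_2(g)+(t+1-w')\alpha_1(g)=\Phi_w(\theta+w-w').$$
\end{enumerate}
\end{lemma}
\begin{proof}
All the traces in Lemma~\ref{l: brauer} vanish. In (1), $p$ divides $s+1$, so it divides $\theta$ and none of the $\mu_w$. Hence $1+\kappa(g)=0$, as required.

In (2), $\theta\equiv\mu_w\pmod p$. Thus $\chi_{w''}(g)=0$ for $w''\notin\{w,w'\}$, and $\chi_w(g)=-1$ if $w'\neq w$. It follows that $\tr(gM)\equiv\theta-\mu_w\pmod{\mu_{w'}}$, and that
$$\tr(gM(M-\mu_{w'}I))=\theta(\theta-\mu_{w'})-\mu_w(\mu_w-\mu_{w'}).$$
Now use \eqref{e: quadratic}.
\end{proof}

Since $\Phi_{-u}=\Phi_w+w+u$ and $\Phi_w<\theta$, the number in (2) satisfies
\begin{equation}\label{e: tracebound}
0<\Phi_w(\theta+w-w')\leq\theta\,\Phi_{-u}.
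\end{equation}

The last lemma of this section is the counting argument of \cite{gill}, with fixed points replaced by points moved a given distance. It is proved by counting pairs.

\begin{lemma}\label{l: counting}
Let $G$ be point-transitive, let $C$ be a union of conjugacy classes of $G$, and let $k_i$ be the number of elements of $C$ moving a given point a distance $2i$. Then $\sum_{g\in C}\alpha_i(g)=vk_i$.
\end{lemma}

\section{Proving Theorem A}\label{s: thma}

We must derive a contradiction from the following.

\begin{hypothesis}
The group $G\leq\Aut(\Gamma)$ is point-transitive and has an elementary abelian normal $p$-subgroup $N$ of order $m>1$.
\end{hypothesis}

\subsection{Semiregularity}

\begin{lemma}\label{l: semiregular}
The group $N$ is semiregular on points. If it is not semiregular on lines, then $p\mid s+1$ and $m\mid t\Phi$.
\end{lemma}
\begin{proof}
A point $x$ lies on at most one line $\ell$ with $N_\ell\not\leq N_x$. Indeed, if $a,b\in N$ move $x$ and fix different lines through $x$, then $x,x^{ab}$ and $x^a,x^b$ contradict Lemma~\ref{l: quad}.

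All point stabilizers in $N$ have the same order. Suppose that $x,y\in\ell$ and $N_x\neq N_y$. For $a\in N_x\setminus N_y$ and $b\in N_y\setminus N_x$, Lemma~\ref{l: quad} applied to $x,x^b$ and $y,y^a$ shows that $a$ and $b$ fix $\ell$. Thus $N_x<N_\ell$. Consequently $N_x$ fixes every line through $x$, and fixes at least $t$ of them pointwise. The same holds at every point fixed by $N_x$. So $\Fix(N_x)$ contains a cycle, and $N_x=1$ by Lemma~\ref{l: fix}(2).

If some line has a non-trivial stabilizer, then $p\mid s+1$, and each point lies on exactly one such line. There are $\Phi$ of these lines, and $N$ is semiregular on the other $t\Phi$.
\end{proof}

We apply Lemma~\ref{l: counting} with $C=N\setminus\{1\}$. If $p\nmid\Phi$, then $m\leq s+1$, and Lemma~\ref{l: trace}(1) shows that $v$ divides $(m-1)(\Phi-F(0))$. This contradicts \eqref{e: F0}. So $p\mid\Phi_w$ for some $w$, and Lemma~\ref{l: trace}(2) gives a positive integer
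\begin{equation}\label{e: K}
K=k_2+(t+1-w')k_1=\frac{(m-1)\,\Phi_w\,(\theta+w-w')}{v}.
\end{equation}

By Lemma~\ref{l: semiregular}, $m$ divides $t\Phi$ or $\gcd(s+1,t+1)\Phi$. If $p$ divides both $s+1$ and $t+1$, then $\Phi\equiv n/2\pmod p$. Therefore $m\mid\Phi_w$, apart from one \emph{exceptional case}: $n=6$, $p=3$, $m\mid3(s+1)$ and $N$ is semiregular on lines.

\subsection{The octagon situation}

Let $n=8$. By \eqref{e: tracebound} and \eqref{e: K},
$$\Phi_{-u}>m-1\geq\Phi_0\Phi_u/(t+1).$$
If $s,t\geq3$, then $\Phi_0/(t+1)>2$ and $\Phi_u/\Phi_{-u}\geq13/25$, a contradiction. If $(s,t)=(4,2)$, the display gives $13>15$. If $(s,t)=(2,4)$, it forces $m=13$, and then $w'=w$ and $K=4/3$. So Theorem A holds for octagons.

\subsection{The hexagon situation}

Let $n=6$, and put $\Phi'=\Phi_{-w}$ and $\nu=\mu_{-w'}$. Then
$$K=\frac{m-1}{s+1}\Bigl(1+\frac{\nu}{\Phi'}\Bigr),\qquad \nu\geq s+t-u\geq\max\{u,\tfrac34t\}.$$
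Outside the exceptional case we write $mk=\Phi_w=\Phi'-2w$. Then $k$ is odd, and $m-1\leq u^2+u\leq2\Phi'$.

\smallskip
{\bf Case 1: $N$ is semiregular on lines and $k_1>0$.} If $x\sim x^a$, then $a$ moves each of the other $s-1$ points of the line $xx^a$ a distance $4$, along a geodesic through $x^a$. So $k_2\geq(s-1)k_1$. Pairing $a$ with $a^{-1}$ gives $k_1\geq2$. Hence $K\geq2\nu$.

In the exceptional case $\Phi'\geq7$, and so $K<3(1+\nu/7)<2\nu$. Otherwise
$$K\leq\frac{st+u}{s+1}+\frac{2\nu}{s+1}<\frac43\nu+\frac23\nu.$$
Both are contradictions.

\smallskip
{\bf Case 2: $k_1=0$.} By Lemma~\ref{l: trace}(2), $h=\Phi_w/\mu_{w'}$ is an integer. Hence $s$ and $t$ are coprime, and so they are squares. In particular $u\geq6$, and we are not in the exceptional case. As $\mu_{w'}\geq u+1$ and $h$ is coprime to $u$, we have $h\leq u-1$.

Put $e=\gcd(\Phi',\nu)$ and $E=\Phi'/e$. Since $K$ is an integer, $E\mid m-1$, and therefore $E\mid2w+k$. Now
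$$\Phi'+\nu=\mu_{w'}(h+1)\ \text{ if }w'=w,\qquad \Phi'-\nu=\mu_{w'}(h-1)=(s-1)(t-1)\ \text{ if }w'=-w.$$
The number $e$ is odd and coprime to $\mu_{w'}$, and $8\mid(s-1)(t-1)$. So $e$ divides $(h+1)/2$ or $(h-1)/8$ respectively. In particular $e\leq u/2$, whence $E>2u-2$ and $k<u$. Thus $E\leq|2w+k|<3u$.

If $w'=-w$, then $e<u/8$. If $w'=w=u$, then $h<u/3$ and $e\leq u/4$. Either way $E>3u$, a contradiction. If $w'=w=-u$, then $E\mid2u-k$ forces $E=2u-1$. But $4\Phi'=(2u-1)^2+3$, so $2u-1$ divides $3$, which is false.

\smallskip
{\bf Case 3: $N$ is not semiregular on lines.} Here $k_1\geq2$. Also $p\mid\theta$, so $w'=w$. Put $\tau=t+1$. Then $K=(m-1)\tau/\Phi'$ is even, and $2(\tau-w)\leq K\leq2\tau$. Hence $w=u$. The integer $y=\tau-kK$ satisfies
\begin{equation}\label{e: y}
y\,(u^2+u+1)=(2u+k)\tau.
\end{equation}
If $k=1$, then $\Phi'\mid3\tau$. As $\Phi'>2\tau$, this gives $(3-s)t=u-2$, which is incompatible with $u^2=st$. So $k\geq3$. From $6(\tau-u)\leq kK<\tau$ we get $\tau<1.2u$.

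Suppose that $y\geq3$. If $\tau\leq u+1$, then $k\leq(u-2)/2$. If $\tau\geq u+2$, then $K\geq4$ and $k<0.3u$. In both cases $(2u+k)\tau<3\Phi'$, contrary to \eqref{e: y}. If $y=1$, then $k$ divides both $t$ and $\Phi_w$, which are coprime. If $y=2$, then \eqref{e: y} gives $k\equiv2\pmod t$, whereas $3\leq k<t$.

This proves Theorem A.

\section{Proving Lemma A}\label{s: lemmaa}

No polygons appear in this section, and its notation is independent of what came before. Let $T=X/Z(X)$, where $X=\bG_\sigma$ and $\bG$ is a simply connected simple algebraic group of rank $\ell$ in odd characteristic $p$. Let $q$ be the field parameter of $T$, and let $\epsilon=\pm1$ satisfy $q\equiv\epsilon\pmod4$. A minus sign, as in $\SL_n^-$ or $E_6^-$, denotes the twisted group. We identify subgroups of $T$ with their preimages in $X$, and $2$-subgroups with the Sylow $2$-subgroups of their preimages. We exclude the groups
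\begin{equation}\label{e: small}
\PSL_3(3),\quad \PSL_4(3),\quad \PSL_5(3),\quad \mathrm{PSp}_4(3),\quad \mathrm{PSU}_3(5),\quad {}^2G_2(3)'.
\end{equation}

\subsection{The subgroup $N$}\label{ss: N}

For $T\neq{}^2G_2(q)$, take a Sylow $1$-torus of $\bG$ if $\epsilon=1$, and a Sylow $2$-torus if $\epsilon=-1$. Let $\Lambda$ be its cocharacter lattice and $\bA$ its centralizer. Then $\bA$ is a maximal torus, and $N_X(\bA)$ contains a Sylow $2$-subgroup $S$ of $X$ \cite[\S25]{mt}. The group $A=\bA_\sigma$ contains a copy of $\Lambda/4\Lambda$, on which $N_X(\bA)/A$ acts faithfully.

If $T$ is symplectic, orthogonal or $\PSL_n^{-\epsilon}(q)$, then $N_X(\bA)$ preserves a decomposition of the natural module
$$V=V_0\oplus V',\qquad V'=V_1\oplus\dots\oplus V_m,\qquad \dim V_1=\dots=\dim V_m=2,$$
and induces $S_m$ on the summands of $V'$. In the symplectic case $V_0=0$, and in the linear and unitary cases $\dim V_0\leq1$. In these cases we put $Y=\prod_{i\geq1}(S\cap\SL(V_i))$, a product of generalized quaternion groups. In the orthogonal case $V_0$ has dimension at most $1$ or is a plane of type $-\epsilon$, and $N_X(\bA)$ corresponds to $(O_2^\epsilon(q)\wr S_m\times O(V_0))\cap\Omega(V)$.

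We define $N$ by the first of the following rules that applies.
\begin{enumerate}
\item[(N1)] If $T={}^2G_2(q)$, then $N$ is the normalizer of a Klein $4$-group.
\item[(N2)] If $X=\Sp_n(3)$ or $\SL_n(3)$, then $N$ is the stabilizer of the decomposition above.
\item[(N3)] If $X=\SL_n^\pm(q)$ with $n\neq2,4$, then $N$ is the monomial subgroup, taken with respect to an orthonormal basis in the unitary case.
\item[(N4)] Otherwise $N=N_X(\bA)$.
\end{enumerate}

We shall use the following remark several times.
\begin{itemize}
\item[$(*)$] Let $y$ be a $2$-element without eigenvalue $-1$ that permutes the summands of a direct sum of $a$-dimensional subspaces. If $\dim[V,y]<2a$, then $y$ fixes every summand.
\end{itemize}
Indeed, on the sum over a non-trivial cycle the eigenvalues of $y$ are closed under negation, so none of them is $1$.

\begin{lemma}\label{l: local}
Let $S$ be a Sylow $2$-subgroup of $T$. There is a subgroup $1\neq P\leq S$ with $N=N_T(P)$, up to conjugacy, such that one of the following holds.
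\begin{enumerate}
\item[(a)] Every $\Aut(T)$-conjugate of $P$ in $S$ is $S$-conjugate to $P$.
\item[(b)] There is a subgroup $Y\neq1$, weakly closed in $S$ with respect to $\Aut(T)$, such that every $\Aut(T)$-conjugate of $P$ in $S$ is $N_T(Y)$-conjugate to $P$. Moreover $N=D(N\cap N_T(Y))$ for an abelian group $D$.
\end{enumerate}
Neither $N$ nor $N_T(Y)$ has a composition factor of type ${}^2F_4$.
\end{lemma}
\begin{proof}
In case (N1) take $Y=S\cong2^3$ and let $P$ be a Klein $4$-group. Then $N_T(Y)=2^3{:}7{:}3$ and $N=(2^2\times D_{(q+1)/2}){:}3$ \cite{kleidman}. So (b) holds, with $D$ cyclic of order $(q+1)/4$.

Let $X$ be $\Sp_{2m}(q)$ with $m\geq1$, or $\SL_n(3)$. By $(*)$, $Y$ is generated by the elements $y\in S$ that have $\dim[V,y]=2$ and no eigenvalue $-1$. So $Y$ is weakly closed. For $q=3$ take $P=Y$. Otherwise take $P=O_2(A)$. Its conjugates in $S$ are products of cyclic subgroups of index $2$, one from each quaternion factor of $Y$. If the factors have order greater than $8$, this gives (a). If they have order $8$, then $N_X(Y)=\SL_2(3)\wr S_m$, and (b) holds with $D=A$.

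Next let $X=\SL_n^{-\epsilon}(q)$ be as in (N3), and let $P$ consist of the diagonal matrices in $X$ with entries $\pm1$. Suppose that a conjugate $P'\leq S$ has an orbit of length $2^a$ on $\{V_1,\dots,V_m\}$. On the sum of this orbit, $P'$ induces a group of rank at most $a+2$. The sum is spanned by $2^{a+1}$ eigenlines of $P'$, so the rank is also $\min\{2^{a+1},n-1\}$. As $n\neq4$, we get $a=0$. Thus $P'$ is determined by the Klein $4$-groups it induces on the $V_i$. A Sylow $2$-subgroup of $\GL_2^{-\epsilon}(q)$ is semidihedral, and its Klein $4$-subgroups are conjugate under its intersection with $\SL_2(q)$. So $P'$ is $Y$-conjugate to $P$.

In the remaining cases take $P=O_2(A)$. The lattice $\Lambda$ has rank at least $2$ and is spanned by coroots, so no root is trivial on $\Lambda/4\Lambda$. Hence $C_{\bG}(P)^\circ=\bA$, $C_X(P)=A$ and $N_X(P)=N$. If $P$ is not weakly closed, there is a conjugate $P'\neq P$ such that $P$ and $P'$ normalize each other. Then $[P,P',P']=1$, so every $w\in P'A/A$ satisfies $(w-1)^2\Lambda\subseteq4\Lambda$. For an involution $w$ this says that $w\equiv1\pmod2$, so $\Lambda$ is the orthogonal sum of the eigenlattices of $w$.

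Unless $X=\SL_4^{-\epsilon}(q)$, the lattice $\Lambda$ is an indecomposable root lattice, so $w=-1$. An element with square $-1$ has $(w-1)^2=-2w$, so $P'A/A=\{\pm1\}$. By symmetry $|P:C_P(P')|=2$. But $-1$ centralizes a subgroup of index at least $4$ in $\Lambda/4\Lambda$, a contradiction. If $X=\SL_4^{-\epsilon}(q)$, then $w$ fixes $V_1$ and $V_2$, and raises the eigenvalues of $A$ on one of them to the power $-\epsilon q$. These eigenvalues include one of order $8$, and $(\epsilon q+1)^2\equiv4\pmod8$. This contradicts $[P,P',P']=1$.

The last assertion is clear from these descriptions.
\end{proof}

\subsection{The maximal subgroups of odd index}

We use the following part of the odd degree theorem of Liebeck and Saxl \cite{ls} and Kantor \cite{kantor}; see also \cite{maslova} and \cite[Theorem 2.22]{bk}. From now on $\mathrm{PSp}_4(q)$ and $\PSL_4^\pm(q)$ are regarded as orthogonal groups.

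\begin{theorem}\label{t: odd}
Let $T$ be as above, but not $\PSL_2(q)$ or ${}^2G_2(q)$, and let $M$ be a maximal subgroup of odd index. Up to automorphisms of $T$, either $M$ is the normalizer of a subfield subgroup over $\mathbb F_{q_0}$, where $q=q_0^c$ for an odd prime $c$, or one of the following holds.
\begin{enumerate}
\item $T$ is classical, and $M$ stabilizes a proper non-zero subspace or a decomposition of $V$ into isometric subspaces, orthogonal if there is a form; or $(T,M)$ is $(\Omega_7(q),\Omega_7(2))$ or $(\mathrm P\Omega_8^+(q),\Omega_8^+(2))$.
\item $T$ is $E_6^\epsilon(q)$, $E_7(q)$ or $E_8(q)$, and $M$ normalizes a proper connected subgroup $\bM$ of maximal rank in $\bG$.
\item $T$ is $F_4(q)$ or $E_6^{-\epsilon}(q)$, and either $M/O_p(M)$ has a central involution, or $M$ has type $D_4.S_3$ or $T_2D_4.S_3$ respectively.
\item $T$ is $G_2(q)$ or ${}^3D_4(q)$, and $M$ centralizes an involution or has type $A_2^\epsilon.2$ or $T_2A_2^\epsilon.2$ respectively; or $M=G_2(q)<{}^3D_4(q)$; or $M$ is $2^3.\PSL_3(2)$ or $G_2(2)$ in $G_2(q)$.
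\end{enumerate}
\end{theorem}

Automorphisms preserve the class of $N$, so they cause no difficulty. Subfield subgroups do not contain $A$. Otherwise the corresponding Frobenius map $\sigma_0$ would fix $A$ modulo $Z(\bG)$, and so would preserve $\bA=C_{\bG}(A)^\circ$. This gives $|A|\leq|Z(\bG)|\,|\bA_{\sigma_0}|\leq(\ell+1)(q_0+1)^\ell<(q-1)^\ell$, which is false.

\subsection{Preliminaries for a proof of Lemma A}

Put $R=|T:L|_{p'}/|T:L|_p$. In case (N1), $N$ is maximal \cite{kleidman} and has index $q^3(q-1)(q^2-q+1)/6$, so $R<3/2$. In all other cases the order formula gives $|X|_{p'}\leq q^\ell|X|_p$, and we draw two consequences.

In cases (N3) and (N4), $N$ is an extension of a torus of order at least $(4q/5)^\ell$ by a group $W$. Hence
\begin{equation}\label{e: smallL}
R\leq(5/4)^\ell\,|L|_p/|W|_{p'}.
\end{equation}
If $\bM$ is a $\sigma$-stable connected reductive subgroup of maximal rank, then $|\bM_\sigma|_{p'}\geq(q-1)^\ell|\bM_\sigma|_p$. So if $|L|=c\,|\bM_\sigma|$, then
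\begin{equation}\label{e: bigL}
R\leq\bigl(q/(q-1)\bigr)^\ell\,c_p/c_{p'}.
\end{equation}
Factorials are estimated by $(j!)_3\leq3^{(j-1)/2}$, and by $(j!)_p\leq5^{(j-1)/4}$ for $p\geq5$.

\begin{lemma}\label{l: wreath}
Suppose that $q>3$, and that $X=\Sp_{2m}(q)$, or $X=\SL_4^{-\epsilon}(q)$ and $m=2$. Let $K_1,\dots,K_m\cong\SL_2(q)$ be the commuting subgroups permuted by $N$. If $L\leq NK_1\cdots K_m$, then Lemma A holds.
\end{lemma}
\begin{proof}
Here $|W|=2^mm!$. Suppose that $L\cap K_1\cdots K_m$ projects onto $K_1/Z(K_1)$. Then $L\cap K_1$ is a non-central normal subgroup of $K_1$, so $L=NK_1\cdots K_m$. Now \eqref{e: bigL}, with $c=m!$, gives $R<2$ for $p\geq5$ and $R<6$ for $p=3$.

Otherwise the projection is a proper subgroup of $\PSL_2(q)$ containing $D_{q-\epsilon}$. By Dickson's list its order is prime to $p$, unless $q=9$ and it is $S_4$. So $|L|_p=(m!)_p$ for $p\geq5$, and $|L|_3\leq3^m(m!)_3$ for $p=3$. Then \eqref{e: smallL} gives $R<1$ and $R<16$ respectively.
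\end{proof}

\subsection{Classical groups}

{\bf Case (N3).} The group $N$ is maximal, by \cite[\S3.5]{kl} and \cite[Chapter 8]{bhr}. So \eqref{e: smallL} gives $R\leq2.8^{n-1}/n!<2$ for $p\geq5$, and $R\leq3.75^{n-1}/n!<3$ for $p=3$.

\smallskip
{\bf The groups $\Sp_n(q)$ with $n\neq4$, and $\SL_n(3)$.} Lemma~\ref{l: wreath} covers $n=2$, so let $m\geq3$. Suppose that $N$ preserves a decomposition into subspaces of dimension $a$, as in Theorem~\ref{t: odd}. Then $a\geq2$, since a monomial group over $\mathbb F_3$ contains no quaternion group with $2$-dimensional commutator space. By $(*)$, $Y$ fixes each summand, so each $V_i$ lies in a summand. As $N$ permutes the $V_i$ primitively, the decomposition is $V_1\oplus\dots\oplus V_m$.

For even $n$, then, $L$ preserves this decomposition. If $q>3$ we apply Lemma~\ref{l: wreath}. If $q=3$, then $L=N$, and \eqref{e: bigL} gives
\begin{equation}\label{e: 44}
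R\leq(9/4)^m3^{m-1}/m!<44.
\end{equation}
For odd $n$, $L$ fixes $V_0$ or $V'$, so it lies in a parabolic subgroup $3^{2m}{:}\GL_{2m}(3)$. The group $N$ is irreducible on the unipotent radical, so $L$ contains the radical or meets it trivially. By the even case,
\begin{equation}\label{e: levi}
\text{the image of $L$ in $\GL_{2m}(3)$ is $\GL_2(3)\wr S_m$ or $\GL_{2m}(3)$.}
\end{equation}
If $O_3(L)=1$, then either \eqref{e: 44} holds, or $|T:L|=3^{n-1}(3^n-1)/2$ and $R<3/2$.

\smallskip
{\bf Orthogonal groups of dimension $n\geq5$.} The group $N\cap\Omega(V')$ is irreducible on $V'$. Also $O(V_0)$ is irreducible on $V_0$, except when $q=3$ and $\dim V_0=2$, in which case its invariant $1$-spaces are non-singular. So the smallest $L$-invariant subspace $U\supseteq V'$ is non-degenerate, and $L$ is irreducible on it.

If $\dim U=4$, apply Lemma~\ref{l: wreath}. If $L\geq\Omega(U)$, then $L$ is the stabilizer of $U$, and its index is one of
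$$\frac{q^m(q^m\pm1)}2,\qquad\frac{q^{2m}(q^{m+1}\pm1)(q^m\pm1)}{2(q\pm1)},\qquad\frac{3^m(3^{m+1}\pm1)}2.$$
Each of these has $R<2$.

Otherwise $L\cap\Omega(U)$ is a proper subgroup of odd index in $\Omega(U)$, with the same $p$-part as $L$. It is irreducible by Clifford's theorem, since $2m>\frac12\dim U$. Suppose that it preserves an orthogonal decomposition into isometric subspaces of dimension $a\geq3$. Take $y_i\in SO(V_i)$ of order $4$. By $(*)$ the elements $y_iy_j^{\pm1}$ of $N$ fix all summands, so each $V_i$ lies in one summand. The $V_i$ cannot all lie in the same summand, so by primitivity they lie in different ones, and $3m\leq2m+2$. Thus $m=2$ and $V$ is a sum of two isometric $3$-spaces. This is impossible, because $V$ has non-square discriminant when $\dim V_0=2$.

So $a\leq2$, and Theorem~\ref{t: odd} gives
\begin{equation}\label{e: orth}
|L|_p\leq(n!)_p,\quad\text{or}\quad m=3,\ |L|_p\leq|\Omega_7(2)|_p,\quad\text{or}\quad m=4,\ |L|_p\leq|\Omega_8^+(2)|_p.
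\end{equation}
Here \eqref{e: smallL} implies that $R\leq2(5/8)^m|L|_p/(m!)_{p'}$. In the first case of \eqref{e: orth} this is at most $2\cdot3.25^m/m!<12$ for $p=3$. For $p\geq5$ it is at most $2\cdot2.1^m/m!$, which is less than $2$ when $m\geq4$. For $m=2$ and $m=3$ we have $|L|_p\leq5$ and $|L|_p\leq7$ respectively, and again $R<2$. In the other two cases $|L|_p$ divides $3^4\cdot5\cdot7$ or $3^5\cdot5^2\cdot7$, and we get $R<20$ for $p=3$ and $R<1$ for $p\geq5$.

\subsection{Exceptional groups}

Let $M\geq L$ be a maximal subgroup of $T$.

In case (2) of Theorem~\ref{t: odd}, the roots are distinct non-trivial characters of $P=O_2(A)$, and $N$ permutes them transitively. The Lie algebra of $\bM$ is $N$-invariant and proper, so it contains no root space. Thus $\bM\leq C_{\bG}(P)^\circ=\bA$, and $L=N$. Now \eqref{e: smallL} gives $R<1$.

In cases (3) and (4), $O_p(N)=1$, and an element of order $3$ in $W$ acts without fixed points on $O_2(A)$. So $N$ has no central involution, and neither has $M/O_p(M)$. The subgroup $G_2(q)$ of ${}^3D_4(q)$ does not contain $A$. If $M$ is $2^3.\PSL_3(2)$ or $G_2(2)$, then $|L|_p$ divides $3^3\cdot7$, and \eqref{e: smallL} suffices.

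In what remains $M=NJ$, where $J$ is a normal subgroup $\SL_3^\epsilon(q)$ or $\mathrm{Spin}_8^+(q)$ of $M$. By the weak closure of $P$, the group $N\cap J$ is the subgroup that \S\ref{ss: N} attaches to $J$. If $L\geq J$, apply \eqref{e: bigL} with $c=2$ and $\ell\leq4$, or with $c=6$ and $\ell\leq6$. If not, we apply the classical case to $L\cap J$. For $J=\SL_3^\epsilon(q)$ we get $L=N$, and $|W|=12$. For $J=\mathrm{Spin}_8^+(q)$, \eqref{e: orth} shows that $|L|_p$ divides $3^6\cdot5^2\cdot7$, and $|W|=1152$. In both cases \eqref{e: smallL} gives $R\leq\gamma(p)$.

This proves Lemma A.

\section{Theorem B and the corollary}\label{s: thmb}

We return to the notation of \S\ref{s: framework}. Until \S\ref{ss: singer}, $\Gamma$ is an octagon. We begin with a counterpart of Baer's theorem, in which no transitivity is assumed.

\begin{lemmab}
If $s+t$ is odd, then $\Fix(P)$ is a thick suboctagon for every $2$-subgroup $P$ of $\Aut(\Gamma)$.
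\end{lemmab}

\subsection{A proof of Lemma B}

By duality let $s$ be odd and $t$ even. In $\Fix(P)$ points have odd valency and lines have even valency. By induction on $|P|$ it is therefore enough to treat an involution $g$. Let $g$ fix $f_0$ points, $f_1$ lines and $f$ flags.

If a vertex $y$ is not opposite $y^g$, then $g$ fixes the midpoint of the geodesic joining them. Hence
$$\alpha_1=(s+1)f_1-f,\qquad\alpha_2=s\bigl((t+1)f_0-f\bigr),\qquad\alpha_3=Q\alpha_1.$$
If $y$ is opposite $y^g$, then $g$ permutes the geodesics joining them. The number of these with a fixed midpoint is odd if $y$ is a point, and even if $y$ is a line. From \eqref{e: F} we get
\begin{equation}\label{e: inv}
\Phi-\Pi\kappa(g)=(Q+1-s+s^2)\alpha_1-(s-1)\alpha_2-(s-1)(s^2+1)f_0.
\end{equation}
We also record an identity, in which $\rho=s^2+s+1$:
\begin{equation}\label{e: rho}
\Phi-\Pi+(s-1)(Q+\rho)=(s-1)t^2(s+t\rho).
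\end{equation}
Since $\theta$ is even and the $\mu_w$ are odd, Lemma~\ref{l: brauer} says that $1+\kappa(g)$ is the multiplicity of $0$ as an eigenvalue of $M_g$.

\smallskip
{\bf No fixed points.} No point is opposite its image, so $v=(1+Q)\alpha_1$. The right side of \eqref{e: inv} exceeds $v$, while the left side is $\Phi+\Pi<v$. So $g$ fixes a point, and hence a flag.

\smallskip
{\bf A tree.} Suppose that a fixed line $\ell$ has a point which is not fixed. Follow a path of length $4$ from $\ell$ through this point, ending at a line $y$. Then $y$ is opposite $y^g$, with $\ell$ as a fixed midpoint. There is a second fixed midpoint, and it is opposite $\ell$. As lines are not leaves, the tree has diameter at least $10$, which is impossible.

So fixed lines are fixed pointwise, and $f_0=1+sf_1$, $\alpha_1=0$ and $\alpha_2=s(t+1+(Q-1)f_1)$. Every point is within distance $4$ of a fixed point, so $v\leq f_0+(1+Q)\alpha_2$. This simplifies to
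$$f_1\geq Q+t+1.$$
On the other hand $M_g=BB^{\mathsf T}$, where $B$ is the point-line incidence matrix of the tree over $\mathbb F_2$. The matrix $B^{\mathsf T}B$ annihilates the all-one vector, so $M_g^2$ has rank less than $f_1$. Thus $\kappa(g)\geq f_0-f_1$. With \eqref{e: inv} and \eqref{e: rho} this gives $(s+t)f_1\leq s+t\rho$. So $f_1\leq Q+1$, a contradiction.

\smallskip
{\bf A weak suboctagon that is not thick.} All its points are thick. By \cite[Theorem 1.6.2]{vm} its points and lines are the vertices and flags of a thick quadrangle of order $(a,b)$, with $a$ and $b$ even. So $f=2f_1$ and $f_1-f_0=a^2b^2-1$.

The incidence graph of the quadrangle has simple eigenvalues $\pm\sqrt{(a+1)(b+1)}$, and its other eigenvalues are $0$ and $\pm\sqrt{a+b}$. As $M_g$ is the identity plus the adjacency matrix of this graph, we get $1+\kappa(g)=2$. Now \eqref{e: inv} and \eqref{e: rho} give
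$$(Q+\rho)\,a^2b^2=t^2(s+t\rho).$$
So $(Q+\rho)(s+t\rho)$ is a square. But it is congruent to $(s+t+2)(s+t)\equiv3\pmod4$. This contradiction proves Lemma B.

\subsection{The socle}

In this subsection $G$ is any point-transitive group of automorphisms of $\Gamma$.

\begin{lemma}\label{l: even}
Both $s$ and $t$ are even. If $P\neq1$ is a $2$-subgroup of $G$, then $\Fix(P)$ is a tree or a thick suboctagon, with fewer than $2Q^2$ points and fewer than $2Q^2$ lines.
\end{lemma}
\begin{proof}
The product $st$ is even. Suppose that $s+t$ is odd, and let $S$ be a Sylow $2$-subgroup of $G$. By Lemma B, $\Fix(S)$ is a thick octagon, and by Sylow's theorem $N_G(S)$ is transitive on its points. The group induced has odd order, so it is soluble, contrary to Theorem A.

So the number of flags is odd, and all valencies in $\Fix(P)$ are odd. This gives the two possibilities. A tree lies in a ball of radius $4$, which has at most $1+s(t+1)(1+Q)<2Q^2$ points.

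For a suboctagon of order $(s',t')$, use Lemma~\ref{l: fix}(3) to choose a fixed point $x$ on a line $\ell$ that is not fixed. Join $x$ to each fixed point opposite it by the geodesic through $\ell$. If two of these geodesics shared their first five edges, the vertex where they part would be fixed, and so would $\ell$. Hence $s'^4t'^3\leq Q^2$, and the suboctagon has at most $\frac32\cdot\frac87s'^4t'^3<2Q^2$ points. The bounds for lines are dual.
\end{proof}

\begin{lemma}\label{l: simple}
The group $G$ is almost simple.
\end{lemma}
\begin{proof}
By Theorem A the socle is a product $X=T_1\times\dots\times T_k$ of non-abelian simple groups. Suppose that $k\geq2$. Choose a point $x$ with $|(T_2)_x|$ minimal. As $v$ is odd, $x$ is fixed by a Sylow $2$-subgroup $S_i$ of each $T_i$.

Suppose that $\Fix(S_1)$ and $\Fix(S_2)$ are both suboctagons. By Lemma~\ref{l: fix}(3), $S_1$ moves some line $\ell$ through $x$. For each $y\in\ell$, Lemma~\ref{l: quad} shows that $(T_2)_y$ fixes $x$, and so $(T_2)_y=(T_2)_x$. Thus $S_2$ fixes $\ell$ pointwise, contrary to Lemma~\ref{l: fix}(3).

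After relabelling, then, $\Fix(S_1)$ is a tree. Its central vertex $c_1$ is fixed by $N_G(S_1)$, and in particular by $T_2\cdots T_k$. By Lemma~\ref{l: cover}, $G$ must permute the $T_i$ transitively. So each $\Fix(S_i)$ is a tree, with central vertex $c_i$ say. Since $N_G(T_1)=T_1N_G(S_1)$ and $c_1^{T_1}\subseteq\Fix(S_2)$, we have $\Phi\leq|c_1^G|<2kQ^2$. Hence $k\geq3$.

The vertices $c_1$ and $c_2$ are at distance at most $4$, and their stabilizers in $X$ generate $X$. So the $X$-images of the geodesic joining them form a connected subgraph. This subgraph is fixed by $T_3$, so it is a tree. Therefore $X$ fixes a vertex, contrary to Lemma~\ref{l: cover}.
\end{proof}

\subsection{Vertex subgroups}

Let $T$ be the socle of $G$. The group $G/T$ is soluble and $v$ is odd, so the preimage of a Hall $2'$-subgroup of $G/T$ is still point-transitive. We may therefore prove Theorem B under the following hypothesis.

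\begin{hypothesis}
The group $G$ is point-transitive with simple socle $T$, the index $|G:T|$ is odd, and $S$ is a Sylow $2$-subgroup of $T$. Theorem B holds for all octagons with fewer points than $\Gamma$.
\end{hypothesis}

Call $L<T$ a \emph{vertex subgroup} if $L=T_y$ for a vertex $y$ with $y^T=y^G$.

\begin{lemma}\label{l: witt}
Let $1\neq P\leq S$. Suppose that every $G$-conjugate of $P$ in $S$ is $S$-conjugate to $P$, and that $N_T(P)$ has no composition factor of type ${}^2F_4$. Then the fixed points of $P$ lie on one line, and $N_T(P)$ lies in a vertex subgroup.
\end{lemma}
\begin{proof}
Let $S$ fix the point $x$. Every $G$-conjugate of $P$ in $G_x$ is $G_x$-conjugate to $P$, so $N_G(P)$ is transitive on the points of $\Fix(P)$. By induction $\Fix(P)$ is not a suboctagon. So it is a tree, and $N_G(P)$ fixes a central vertex $y$. By transitivity, $y$ is either the only fixed point or a line containing all the fixed points. The Frattini argument gives $G=TN_G(P)$, so $y^T=y^G$.
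\end{proof}

\begin{lemma}\label{l: index}
Let $L$ be a vertex subgroup, of index $d$ in $T$.
\begin{enumerate}
\item The index $d$ is a multiple of $\Phi$. The action of $T$ on the cosets of $L$ is not $2$-transitive, and each involution fixes fewer than $2d^{2/3}$ cosets.
\item If $p$ is an odd prime and $(p,Q)\neq(3,8)$, then $d_{p'}>\gamma(p)\,d_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{l: cover}, $d=k\Phi>Q^3$ with $k\leq\max\{s,t\}+1$. In a $2$-transitive orbit all distances would be at most $4$, giving $d<2Q^2$. The bound for involutions follows from Lemma~\ref{l: even}.

If $Q=8$, then $d=585k$ with $k\leq5$, and (2) is checked directly. Otherwise $s,t\geq4$ and $Q\geq32$. The prime $p$ divides at most one $\Phi_w$, so
$$\frac{d_{p'}}{d_p}\geq\frac{\Phi_0\Phi_u}{k\,\Phi_{-u}}\geq\frac{17}5\cdot\frac{25}{41}>2.$$

Now let $p=3$, which does not divide $\Phi_u\Phi_{-u}=1+Q^2$. We have $\Phi_0=1+8j^2$ for an integer $j\geq2$, and we claim that this is not a power of $3$. Otherwise $8j^2=(3^b-1)(3^b+1)$ for some $b$, so one of the two factors is a square, which forces $b=1$ and $j=1$. Thus $(\Phi_0)_{3'}\geq5$, and
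$$\frac{d_{3'}}{d_3}\geq\frac{25(1+Q^2)}{k(1+Q)}>\frac{25(Q-1)}k\geq25\cdot\frac{23}7>80.\qedhere$$
\end{proof}

The next lemma holds for every finite thick octagon.

\begin{lemma}\label{l: abelian}
An abelian group $D$ of automorphisms is not transitive on a cover.
\end{lemma}
\begin{proof}
Suppose that it is. By Lemma~\ref{l: cover} the action is regular, so $|D|\geq\Phi$. Let $x$ be any point, on a line $\ell$ of the cover. Choose $x'\neq x$ on $\ell$, then $x''\sim x'$ off $\ell$, and then $a\in D$ with $x''\in\ell^a$. The geodesic from $x$ to $x^a$ has length at most $6$ and passes through $\ell$. So $D_x\leq D_\ell=1$.

Thus $|D|$ divides $v$, and $D$ has an element $g$ whose order is a prime dividing some $\Phi_w$. Each $\alpha_i(g)$ is a multiple of $|D|$. By Lemma~\ref{l: trace}(2) and \eqref{e: tracebound}, $|D|\leq\theta\Phi_{-u}<\Phi$, a contradiction.
\end{proof}

\subsection{The simple groups}

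Suppose first that $T$ is sporadic, is the Tits group, or is alternating of degree at most $13$. Then $G=T$, and by \cite{bvm93} the only point-transitive actions are those of the Tits group on the Ree--Tits octagon of order $(2,4)$ and its dual. Three families remain.

\begin{proposition}
The group $T$ is not of Lie type in odd characteristic $p$.
\end{proposition}
\begin{proof}
Suppose that it is; we count ${}^2G_2(3)'\cong\PSL_2(8)$ as a group in characteristic $2$. Lemma~\ref{l: witt} with $P=S$ shows that $\Phi$ divides $|T|$.

Suppose that $(p,Q)=(3,8)$, so that the valencies in $\Gamma$ are $3$ and $5$. A $3$-group fixing a flag fixes a cycle, and it fixes all neighbours of each fixed vertex of valency $3$. By Lemma~\ref{l: fix}(2) it has order at most $3$. There are $3^3\cdot325$ flags, so $|T|_3\leq81$. Hence $T$ is $\PSL_2(q)$ with $q\in\{9,27,81\}$, or $\PSL_3^\pm(3)$, or $\mathrm{PSp}_4(3)$. None of these has order divisible by $\Phi=585$. So $(p,Q)\neq(3,8)$.

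The number $1+Q^2$ divides $|T|$, its prime factors are congruent to $1$ modulo $4$, and it is either $65$ or at least $1025$. This excludes the first five groups in \eqref{e: small}.

We claim that the group $N$ of \S\ref{ss: N} lies in a vertex subgroup. In case (a) of Lemma~\ref{l: local} this is Lemma~\ref{l: witt}. In case (b), that lemma places $N_T(Y)$ in a vertex subgroup $T_y$. All $T$-conjugates of $P$ in $T_y$ are conjugate in $T_y$. So $N$, and therefore $D$, is transitive on the set $\mathcal O$ of vertices in $y^T$ fixed by $P$.

Suppose that $\Fix(P)$ is a suboctagon. If $y$ is a point, this contradicts Theorem A. If $y$ is a line, then $|y^T|$ is odd, so each point lies on an odd number of lines of $y^T$. Then $\mathcal O$ is a cover of $\Fix(P)$, contrary to Lemma~\ref{l: abelian}. So $\Fix(P)$ is a tree. As $G=TN_G(P)$, the claim follows.

Let $L\geq N$ be a vertex subgroup, of index $d$. Comparing Lemma A with Lemma~\ref{l: index}(2), we find that $T=\PSL_{2m+1}(3)$ with $m\geq3$, and that $O_3(L)\neq1$. The action is not $2$-transitive, so by \eqref{e: levi} the index of $L$ in a parabolic subgroup $3^{2m}{:}\GL_{2m}(3)$ is
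$$d_0=|\GL_{2m}(3):\GL_2(3)\wr S_m|\geq3^{4m(m-1)}/m!.$$
The central involution of $\GL_{2m}(3)$ fixes all $d_0$ cosets in the parabolic subgroup. So $d_0<2d^{2/3}$, where $d=d_0(3^{2m+1}-1)/2$. This gives $d_0<18\cdot3^{4m}$, which is false for $m\geq3$.
\end{proof}

\begin{proposition}
The group $T$ is not alternating of degree $r\geq14$.
\end{proposition}
\begin{proof}
Write $r=4m+j$ with $0\leq j\leq3$. Consider the Klein $4$-subgroups of $S$ that are transitive on four letters and fix the rest. Their supports are disjoint, so they generate a weakly closed subgroup with normalizer $N=(S_4\wr S_m\times S_j)\cap T$. By Lemma~\ref{l: witt}, $N$ lies in a vertex subgroup $L$, of index $d$.

The $3$-cycles in $L$ generate a product of alternating groups on disjoint sets, and $N$ permutes these sets. So either $L$ is the stabilizer of the $j$ remaining letters, or $L=N$.

Let $\phi$ be the proportion of cosets of $L$ fixed by a double transposition. By Lemma~\ref{l: index}(1), $585\leq d<(2/\phi)^3$. In the first case $\phi\geq\binom{r-4}3/\binom r3>0.32$, a contradiction. In the second case $S_4\wr S_m\times S_j$ has at least $(3r-4)/2$ transpositions, each of which meets at most four others. Hence
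$$\phi\geq\frac{(3r-4)(3r-14)}{r(r-1)(r-2)(r-3)}>\frac8{r^2}.$$
So $d=r!/(24^m\,m!\,j!)<(r^2/4)^3$, which is false for $r\geq14$.
\end{proof}

\begin{proposition}
If $T$ is of Lie type in characteristic $2$, then Theorem B holds.
\end{proposition}
\begin{proof}
The groups $\Sp_4(2)'$, $G_2(2)'$ and ${}^2F_4(2)'$ have already been covered. So $T$ has a $BN$-pair, with Borel subgroup $B=N_T(S)$ and simple reflections $r_i$, $i\in I$. By the Bruhat decomposition, the unipotent radical of a parabolic subgroup containing $B$ is weakly closed in $S$ with respect to $T$. Thus Lemma~\ref{l: witt} applies to the radical of each proper parabolic subgroup of $G$-invariant type. If $|I|=1$, then $B$ is a vertex subgroup, contrary to Lemma~\ref{l: index}(1). Since $|G:T|$ is odd, it follows that $G$ has at least two orbits on $I$, and these parabolic subgroups generate $T$.

Let $S$ fix the point $x$. If $N_G(S)$ moved $x$, then each of these parabolic subgroups would fix the line containing $x^{N_G(S)}$, and so would $T$. Hence $N_G(S)\leq G_x$. So $T$ is point-transitive and $T_x\geq B$. We identify the points of $\Gamma$ with the simplices of some type $J\subseteq I$ in the building $\Delta$ of $T$.

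For $i\in J$, the chambers on a panel of cotype $i$ contain distinct points, and we call this set of points an \emph{$i$-row}. The stabilizer of the panel is $2$-transitive on the row. So a line containing two points of a row contains the whole row.

We claim that every line $\ell$ through $x$ contains a row through $x$. Take $y\neq x$ on $\ell$, and a shortest gallery $c_0,\dots,c_k$ with $x\subseteq c_0$ and $y\subseteq c_k$. Its first step has type in $J$. If $k=1$ we are done. Otherwise work in an apartment containing the gallery. Choose $b\neq1$ in the root group of the root containing $c_1$ but not $c_0$, and $a\neq1$ in that of the root containing $c_1$ but not $c_2$. Then $b$ fixes $y$, and $x^b\neq x$ lies in a row with $x$. The element $a$ fixes every chamber on the panel $c_0\cap c_1$, so it fixes $x$ and $x^b$. It moves $c_2$, so it moves $y$. Lemma~\ref{l: quad} gives $x^b\in\ell$, and the claim follows.

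Let $J_0$ be the set of $i\in J$ whose rows lie on lines. For $i\in J_0$ let $\ell_i$ be the line containing the $i$-row of the chamber fixed by $B$. By the claim, every line through $x$ is a $T_x$-image of some $\ell_i$. If $i,j\in J_0$ are not joined in the diagram, then Lemma~\ref{l: quad} applied to $x,x^{r_ir_j}$ and $x^{r_i},x^{r_j}$ shows that $\ell_i=\ell_j$. The diagram has no triangle, so there are at most two distinct lines $\ell_i$. By thickness $T_x$ moves one of them. So some $r_j$ with $j\notin J$ moves some $\ell_i$.

Now $r_i$ fixes $\ell_i$ and moves $x$, while $r_j$ fixes $x$ and moves $\ell_i$. Let $m_{ij}$ be the order of $r_ir_j$ in the Weyl group. The images of the flag $(x,\ell_i)$ under $\langle r_i,r_j\rangle$ form a closed non-backtracking walk of length $2m_{ij}$. Hence $m_{ij}\geq8$, so $T={}^2F_4(q)$, $I=\{i,j\}$ and $J=\{i\}$. Moreover $T$ is flag-transitive, and $T_x$ and $T_{\ell_i}$ are the two maximal parabolic subgroups containing $B$. Therefore $\Gamma\cong\Delta$.
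\end{proof}

By the Classification of Finite Simple Groups, Theorem B is proved.

\subsection{Corollary~\ref{c: singer}}\label{ss: singer}

\begin{proof}[Proof of Corollary~\ref{c: singer}]
By Theorem A and the Odd Order Theorem, a Singer group contains an involution $g$. So $v$ is even and $s$ is odd. By Lemma~\ref{l: even}, $\Gamma$ is a hexagon. Since $g$ fixes no point, $\alpha_2(g)=0$. Now \eqref{e: F} and Lemma~\ref{l: trace}(1) give
$$(1-s)\,\alpha_1(g)=(s^2-1)(t^2-1)>0,$$
which is impossible.

Lines are the maximal cliques of the point graph, so a regular group on that graph is a Singer group. A regular group on the incidence graph has a Singer subgroup of index $2$.
\end{proof}

\end{document}
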